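\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{\normalfont\scshape Theorem}[section]
\newtheorem{prop}[thm]{\normalfont\scshape Proposition}
\newtheorem{lem}[thm]{\normalfont\scshape Lemma}
\newtheorem{cor}[thm]{\normalfont\scshape Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\DeclareMathOperator{\Ell}{Ell}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Log}{Log}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\quot}{\mathrm{quot}}
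\newcommand{\core}{\mathrm{core}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sO}{\mathsf{O}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\git}{/\kern-.35em/}
\newcommand{\ov}{\overline}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\begin{document}

\title{Elliptic Ext operators and Nekrasov--Okounkov formulas of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

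\begin{abstract}
We prove an elliptic Nekrasov--Okounkov formula of arbitrary rank $N$ for every finite subgroup $\Gamma$ of $SL_2(\CC)$.
It expresses the generating function for equivariant elliptic genera of instanton moduli spaces on $\CC^2/\Gamma$, with abelian holonomy at infinity, as the trace of a product of $N$ elliptic Ext operators whose nome is the instanton parameter.
As a consequence, these generating functions satisfy $S$-duality.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Instantons on orbifolds}
The partitions in the Nekrasov--Okounkov formula \cite{NO} are the torus fixed points of the Hilbert schemes of points on $\CC^2$.
The $(q,t)$-analogue of the formula \cite{RW,CRV} computes the equivariant $\chi_y$-genera of these varieties, and Waelder's theorem \cite{Wae} computes their elliptic genera.
Walsh and Warnaar \cite{WW} conjectured a modular version, which concerns the fixed loci of $\ZZ/r\ZZ\subset SL_2(\CC)$.
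Albion Ferlinc and Wen \cite{AW} proved its $(q,t)$-case for $r\ge3$ by extending the Ext operator of \cite{CO,CNO} to wreath Macdonald polynomials.

All of these formulas are about sheaves of rank one.
The Hilbert scheme is the case $N=1$ of the moduli space of framed torsion-free sheaves of rank $N$.
The fixed loci of a finite group $\Gamma\subset SL_2(\CC)$ on the latter are Nakajima's quiver varieties of affine type \cite{Nak94}.
Their genera are the partition functions of $U(N)$ gauge theory with adjoint matter on $\CC^2/\Gamma$, and for $N\ge2$ no product formula is expected.
What should survive is $S$-duality \cite{VW}, that is, modularity in the variable that counts instantons.
We prove a formula, valid in all ranks, which makes this modularity visible.

\subsection{Elliptic Ext operators}\label{IntroExt}
We state the formula first for $\Gamma=\ZZ/r\ZZ$, where it is an explicit identity between two sums over partitions.
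Following \cite{AW}, the box $\square=(i,j)\in\ZZ_{\ge0}^2$ has character $\chi_\square=q^it^j$ and color $j-i$ modulo $r$.
We write $G^{(c)}$ for the part of color $c$ of a series $G$ in $q$ and $t$, and a bar inverts all variables.
Put
\[
M=(1-q)(1-t),\qquad \kappa=(1-u^{-1})(1-uqt),\qquad B_\lambda=\sum_{\square\in\lambda}\chi_\square,\qquad
E_{\lambda,\mu}=qtB_\lambda+\ov B_\mu-MB_\lambda\ov B_\mu .
\]
The character $E_{\lambda,\mu}$ of the Ext bundle is a sum of $|\lambda|+|\mu|$ monomials \cite{CO}.
Let $\theta(z;p)=(z,p/z;p)_\infty$.
For a sum of monomials $G=\sum n_ww$ we set $\rk G=\sum n_w$, $\theta(G;p)=\prod\theta(w;p)^{n_w}$ and $\Omega[G]=\prod(1-w)^{-n_w}$.

Let $\sR$ be the root lattice of $\mathfrak{sl}_r$, let $\varpi_1,\dots,\varpi_{r-1}$ be the fundamental weights, and put $\varpi_0=0$ and $\beta_j=2\varpi_j-\varpi_{j-1}-\varpi_{j+1}$ for $j\in\ZZ/r\ZZ$.
For $\gamma=\sum_{j\ge1}\gamma_j\varpi_j$ write $\xi^\gamma=\prod_j\xi_j^{\gamma_j}$, and define
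\begin{equation}\label{Theta}
\Theta_c(\xi)=\sum_{\gamma\in\varpi_c+\sR}T^{(|\gamma|^2-|\varpi_c|^2)/2}\,\xi^\gamma .
\end{equation}
Fix an $r$-core $\alpha$, and let $H_\mu$, for $\core(\mu)=\alpha$, be the corresponding basis of wreath Macdonald polynomials.
For each color $c$ we define the \emph{elliptic Ext operator} by
\begin{equation}\label{WDef}
\sW_cH_\lambda=\sum_{\core(\mu)=\alpha}u^{-|\quot(\mu)|}\,
\frac{\theta\big(uE^{(0)}_{\lambda,\mu};T\big)}{\theta\big(E^{(0)}_{\mu,\mu};T\big)}\,
\Theta_c\bigg(\xi\,\frac{\sd(\lambda)}{\sd(\mu)}\bigg)H_\mu ,
\qquad
\sd_j(\mu)=\frac{\prod_{\square\in\mu\text{ of color }0}\chi_\square}{\prod_{\square\in\mu\text{ of color }j}\chi_\square}.
\end{equation}
Let $Q^D$ be the grading operator, so that $Q^DH_\mu=Q^{|\quot(\mu)|}H_\mu$.
For $r\ge3$, the main theorem of \cite{AW} identifies $\sW_0$ at $T=0$ with a vertex operator.
We will use the $H_\mu$ only as labels for a basis.

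\subsection{Nekrasov--Okounkov formulas of higher rank}
Fix $N\ge1$, colors $c=(c_1,\dots,c_N)$ and variables $x_1,\dots,x_N$.
We extend the indices to $\ZZ$ by $c_{a+N}=c_a$ and $x_{a+N}=x_a/p$, and put
\[
Q_a=x_a/x_{a+1},\qquad\text{so that}\qquad Q_1\cdots Q_N=p.
\]
The symbol $\sum_{a\prec b}$ denotes a sum over $1\le a\le N$ and all integers $b>a$.
To an $N$-tuple of partitions $\vec\lambda$ we attach
\[
\sT_{\vec\lambda}=\sum_{a,b=1}^N\frac{x_a}{x_b}E_{\lambda^a,\lambda^b}^{(c_b-c_a)},\qquad
v_j=\sum_{a=1}^N\rk B_{\lambda^a}^{(j-c_a)},\qquad
\wt(v)=\sum_{a=1}^N\varpi_{c_a}-\sum_{j=0}^{r-1}v_j\beta_j .
\]
The generating function for the equivariant elliptic genera of the cyclic quiver varieties with framing $c$ is
\[
\mathcal Z_c=\sum_{\vec\lambda}T^{v_0}\xi^{\wt(v)}\,u^{-\rk \sT_{\vec\lambda}/2}\,\frac{\theta(u\sT_{\vec\lambda};p)}{\theta(\sT_{\vec\lambda};p)} .
\]
We also need the infinite products
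\begin{equation}\label{PDef}
\sP_c=\frac1{(p;p)^r_\infty}\,\Omega\Bigg[-\kappa\sum_{a\prec b}\frac{x_a}{x_b}\bigg(\frac1M\bigg)^{(c_b-c_a)}\Bigg],\qquad
\sP(T)=\frac1{(T;T)^r_\infty}\,\Omega\Bigg[-\frac{\kappa T}{1-T}\bigg(\frac1M\bigg)^{(0)}\Bigg].
\end{equation}

\begin{thm}\label{MainCyclic}
For all $r,N\ge1$, all colors $c_1,\dots,c_N$ and every $r$-core $\alpha$, we have
\[
\sP_c\,\mathcal Z_c=\sP(T)^N\,\Tr\big(\sW_{c_1}Q_1^D\,\sW_{c_2}Q_2^D\cdots\sW_{c_N}Q_N^D\big)
\]
as power series in $T,Q_1,\dots,Q_N$.
\end{thm}

On the left, $T$ counts boxes and $p$ is the nome.
On the right, the factors of $p$ count boxes and $T$ is the nome.
Setting $Q_N=0$ turns the elliptic genus into the $\chi_y$-genus and the trace into a vacuum expectation value.

For $N=1$, let $\mathcal Z^\beta(T,p)$ be the part of $\mathcal Z_0$ with core $\beta$, normalized to have constant term $1$.
Then the theorem reads $\sP(p)\mathcal Z^\beta(T,p)=\sP(T)\mathcal Z^\alpha(p,T)$.
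This contains the elliptic conjecture of Walsh and Warnaar, that $\mathcal Z^\beta$ does not depend on $\beta$.
At $p=0$ it is \cite[Theorem~1.2]{AW}, now including $r=2$.

Theorem~\ref{MainCyclic} is the cyclic case of the following, for which the notation is set up in Subsection~\ref{Quiver}.

\begin{thm}\label{Main}
Let $\Gamma\subset SL_2(\CC)$ be finite and let $W=\sum_{a=1}^Nx_a\rho_{c_a}$ be a sum of one-dimensional representations.
Let $\alpha$ be a core and let $\zeta,\zeta'$ be generic stability parameters.
Then
\[
\sP_c\sum_vT^{v_0}\xi^{\wt(v)}\Ell\big(\MM_\zeta(v,W);p\big)=\sP(T)^N\sum_{k\in\ZZ_{\ge0}^N}Q^k\,\mathcal S_{c,k},
\]
where, with $X=\prod_{a\in\ZZ/N\ZZ}\MM_{\zeta'}(\alpha+k_a\delta,\rho_0)$,
\[
\mathcal S_{c,k}=\Ell_X\Bigg(\prod_{a=1}^N\vartheta\big(uE(V^a,V^{a-1});T\big)\,\Theta_{c_a}\bigg(\xi\,\frac{\sd(V^a)}{\sd(V^{a-1})}\bigg);T\Bigg).
\]
\end{thm}

The functions $\mathcal S_{c,k}$ are the components of a meromorphic Jacobi form in the nome $T$.
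This is the promised $S$-duality, and Corollary~\ref{SDual} gives the transformation law.
For cyclic $\Gamma$ the theorem covers all framings.
In types $D$ and $E$ it covers those with abelian holonomy, among them the trivial framing of any rank.
It says nothing about framings that contain an irreducible representation of dimension greater than one.

\subsection{Earlier work}
For trivial $\Gamma$, the formula was predicted in physics, as the theory of M-strings when $p=0$ \cite{HIKLV} and as $T$-duality of little strings in general \cite{KKL,HIR}.
The closest mathematical result we know is the duality formula of Fukuda, Ohkubo and Shiraishi \cite{FOS}, which should give the case $\Gamma=1$, $p=0$ on taking a trace.
We give an independent proof for the plane, based on the blow-up formula of Kuhn, Leigh and Tanaka \cite{KLT}.
Blow-up equations for M-strings, of the kind proved in Proposition~\ref{BlowB}, were proposed in \cite{GHKSW}.

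For nontrivial $\Gamma$ and $p=0$, series with the shape of our right-hand side were derived from string theory by Del Zotto and Lockhart \cite{DZL1,DZL2}, and in types $D$ and $E$ by Ceppi and Lockhart \cite{CL}.
The idea of coupling the Ext classes to the theta functions $\Theta_c$, so as to cancel an anomaly, is theirs.
They conjectured that the orbifold series agrees with one computed on the minimal resolution.
Apart from normalizations, which we have not tried to match, that agreement is an instance of our Theorem~\ref{Wall}.
For genera themselves, invariance under wall-crossing is known in many settings \cite{BL,Wae,Liu,AKL}, and its explanation by the residue theorem for elliptic functions appears in \cite{BEHT,Liu}.
The integrals $\mathcal S_{c,k}$ are not genera, and their integrands have additional poles.
We deal with these by a device modelled on Nekrasov's crossed instantons \cite{Nek}.

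\subsection{Outline of the paper}
Section~\ref{Prelim} collects facts on theta functions and quiver varieties.
In Section~\ref{Plane} we treat the plane, first for $p=0$ and then in general.
Section~\ref{WallSec} proves the wall-crossing theorem.
In Section~\ref{Proof} we pass to the minimal resolution and deduce Theorems~\ref{MainCyclic} and \ref{Main}, along with $S$-duality.

\section{Characters and quiver varieties}\label{Prelim}

\subsection{Characters}
Put $I_\lambda=1-MB_\lambda$. Then
\begin{equation}\label{EI}
E_{\lambda,\mu}=\frac{qt}M\big(1-I_\lambda\ov I_\mu\big),\qquad E_{\mu,\lambda}=qt\,\ov E_{\lambda,\mu}.
\end{equation}
If $G$ is a power series in $T$ and the $Q_a$ without constant term, then $\Omega[G]$ means $\exp\sum_{n\ge1}G_n/n$, where $G_n$ is obtained by raising every variable to the $n$th power.
The inverse of $\Omega$ is denoted by $\Log$.

\subsection{Theta functions}

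\subsubsection{The index}
We use additive variables
\[
q=e^{2\pi\ii\epsilon_1},\quad t=e^{2\pi\ii\epsilon_2},\quad u=e^{2\pi\ii m},\quad \xi^\gamma=e^{2\pi\ii(\gamma,\eta)},\quad T=e^{2\pi\ii\tau}.
\]
For $w=e^{2\pi\ii y}$ let $\vartheta(w;T)=-e^{-\pi\ii y}\theta(w;T)$.
This is an odd function of $y$ with simple zeros on $\ZZ+\tau\ZZ$, and we extend it multiplicatively to sums of monomials.
A meromorphic function $f$ on $\CC^n$ has \emph{index} $\mathcal Q$, an integral quadratic form, if
\[
f(y+a+\tau b)=(-1)^{\mathcal Q(a+b)}e^{-\pi\ii(\tau\mathcal Q(b)+2\mathcal Q(b,y))}f(y)\qquad\text{for all }a,b\in\ZZ^n .
\]
If $G=\sum\pm e^{2\pi\ii y_j}$ for integral linear forms $y_j$, put $c_1(G)=\sum\pm y_j$ and $\ind(G)=\sum\pm y_j^2$.
Then $\vartheta(G;T)$ has index $\ind(G)$, while $\Theta_c$ has index $|\eta|^2$.
A modular transformation $(y,\tau)\mapsto\big(\frac y{c\tau+d},\frac{a\tau+b}{c\tau+d}\big)$ multiplies $\vartheta(G;T)$ by $e^{\pi\ii c\ind(G)/(c\tau+d)}$ and by the $(\rk G)$th power of a nonvanishing function of $\tau$.

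\subsubsection{Expansion in the $Q_a$}
The next lemma explains how the left-hand sides of our theorems are read as power series.

\begin{lem}\label{Expand}
Let $G_{ab}$, for $a,b\in\ZZ/N\ZZ$, be finite characters with $G_{ba}=qt\,\ov G_{ab}$, and let $G=\sum_{a,b=1}^N(x_a/x_b)G_{ab}$. Then
\[
\frac{\vartheta(uG;p)}{\vartheta(G;p)}=\prod_{a=1}^N\frac{\vartheta(uG_{aa};0)}{\vartheta(G_{aa};0)}\cdot\Omega\Bigg[\frac\kappa{qt}\sum_{a\prec b}\frac{x_a}{x_b}G_{ab}\Bigg].
\]
\end{lem}

\begin{proof}
We have $\theta(z;p)=\Omega[-(z+p/z)/(1-p)]$.
For $1\le a<b\le N$, pair a monomial $z$ of $(x_a/x_b)G_{ab}$ with the monomial $qt/z$ of $(x_b/x_a)G_{ba}$.
As $\vartheta$ is odd, the pair contributes
\[
\frac{\theta(uz;p)\,\theta(z/uqt;p)}{\theta(z;p)\,\theta(z/qt;p)}=\Omega\bigg[\frac\kappa{qt}\cdot\frac{z+p\,qt/z}{1-p}\bigg].
\]
The factors coming from $G_{aa}$ that involve $p$ give $\Omega\big[\frac p{1-p}\big((1-u)G_{aa}+(1-u^{-1})\ov G_{aa}\big)\big]=\Omega\big[\frac\kappa{qt}\frac p{1-p}G_{aa}\big]$.
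\end{proof}

\subsection{Quiver varieties}\label{Quiver}

\subsubsection{McKay data}
Let $\rho_0=1,\rho_1,\dots,\rho_{r-1}$ be the irreducible representations of $\Gamma$, and let $\delta_j=\dim\rho_j$.
If $\Gamma$ is cyclic, we take it to be diagonal, let $\bT$ be the diagonal torus of $GL_2(\CC)$, and let $\rho_j$ be the character of the monomials of color $j$.
Otherwise $\bT$ is the group of scalars and $q=t$.
Let $L$ be the $\Gamma\times\bT$-module of linear functions on $\CC^2$, whose $\bT$-character is $q+t$.
From now on $M=1-L+qt$ is a virtual $\Gamma\times\bT$-module.
It satisfies $\ov M=M/qt$ and $1/M=\Sym L$.

Write $M\rho_i=\sum_jM_{ji}\rho_j$ with $\bT$-characters $M_{ji}$.
Then $C_{ij}=\rk M_{ji}$ is the affine Cartan matrix, and
\begin{equation}\label{Mdelta}
\sum_jM_{ji}\delta_j=\sum_jM_{ij}\delta_j=(1-q)(1-t)\,\delta_i .
\end{equation}
Let $\sR$ be the associated finite root lattice, with fundamental weights $\varpi_j$ and $\varpi_0=0$, and let $\beta_i=\sum_jC_{ij}\varpi_j$.
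Thus $(\beta_i,\beta_j)=C_{ij}$ and $\sum_j\delta_j\beta_j=0$.
We define $\Theta_c$, $\wt(v)$, $\sP_c$ and $\sP(T)$ by the formulas of the introduction, with $(\rho_{c_a}\ov\rho_{c_b}/M)^\Gamma$ in place of $(1/M)^{(c_b-c_a)}$.

\subsubsection{The varieties}
Let $V=\bigoplus_jV_j\otimes\rho_j$ have dimension vector $v$, and let $W$ be a $\Gamma$-module. Put
\[
\Rep(V,W)=\Hom_\Gamma(L\otimes V,V)\oplus\Hom_\Gamma(W,V)\oplus\Hom_\Gamma(qtV,W).
\]
Its points are written $(B,i,j)$, and the moment map is $\mu=[B_1,B_2]+ij$.
A \emph{submodule} of $V$ is a subspace preserved by $\Gamma$ and $B$.
We call $\zeta\in\RR^r$ \emph{generic} if $\zeta\cdot v'\ne0$ for all nonzero $v'\in\ZZ_{\ge0}^r$.
A point is \emph{$\zeta$-stable} if $\zeta\cdot\dim U<0$ for each nonzero submodule $U\subset\ker j$, and $\zeta\cdot\dim(V/U)>0$ for each proper submodule $U\supset\im i$.
The quotient of the stable locus of $\mu^{-1}(0)$ by $\prod_jGL(V_j)$ is the smooth variety $\MM_\zeta(v,W)$ of \cite{Nak94}.
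Its $\bT$-fixed locus is compact, and the $V_j$ descend to vector bundles on it.

On a product of two quiver varieties we have the Ext class
\begin{equation}\label{EV}
E(V,V')=\big(qtV\ov{W'}+W\ov{V'}-MV\ov{V'}\big)^\Gamma
=qt\bigg(\frac{W\ov{W'}-(W-MV)\ov{(W'-MV')}}M\bigg)^\Gamma .
\end{equation}
The cotangent bundle is $E(V,V)$.
Since $E(V,V)=qt\,\ov{E(V,V)}$, we have
\begin{equation}\label{c1}
c_1\big(E(V,V)\big)=\tfrac12(\epsilon_1+\epsilon_2)\rk E(V,V)
\end{equation}
identically in the Chern roots of the $V_j$.
We put $\sd_j(V)=(\det V_0)^{\delta_j}/\det V_j$.
A \emph{core} is a dimension vector $\alpha$ for which $\MM_\zeta(\alpha,\rho_0)$ is a point.
The variety $\MM_\zeta(\alpha+k\delta,\rho_0)$ then has dimension $2k$.

\subsubsection{Elliptic integrals}
Let a torus act on a smooth variety $X$ with compact fixed locus.
We write a line bundle with equivariant first Chern class $y$ as $e^{2\pi\ii y}$.
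For a characteristic class $\Psi$, define
\[
\Ell_X(\Psi;p)=\int_X\Psi\,\frac{e(TX)}{\vartheta(T^*X;p)}
\]
by equivariant localization.
If the fixed points are isolated, this is $\sum_x\Psi|_x/\vartheta(T_x^*X;p)$.
The elliptic genus is $\Ell(X;p)=\Ell_X(\vartheta(uT^*X;p);p)$.

\subsubsection{The index of a chain}
For $a\in\ZZ/N\ZZ$, let $V^a$ have dimension vector $\alpha+k_a\delta$ and framing $\rho_0$.
Set $|k|=\sum_ak_a$ and $d_a=k_a-k_{a-1}$.
For any class $U$, put $\eta(U)=-\sum_jc_1(U_j)\beta_j$, so that $\sd(U)^\gamma=e^{2\pi\ii(\gamma,\eta(U))}$.

\begin{lem}\label{Index}
The class $G=\sum_a\big(uE(V^a,V^{a-1})-E(V^a,V^a)\big)$ satisfies $\rk G=0$, $c_1(G)=2|k|m$ and
\[
\ind(G)=2|k|m(m+\epsilon_1+\epsilon_2)+|\Gamma|\epsilon_1\epsilon_2\sum_ad_a^2-\sum_a\big|\eta(V^a)-\eta(V^{a-1})\big|^2,
\]
identically in the Chern roots.
\end{lem}

\begin{proof}
Let $U$ and $U'$ be virtual classes of dimensions $d\delta$ and $d'\delta$.
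In $(MU\ov{U'})^\Gamma=\sum_{i,j}M_{ji}U_i\ov{U'_j}$, write $U_i$ as $d\delta_i$ plus a class of rank zero, and do the same for $U'_j$.
By \eqref{Mdelta}, the result has vanishing rank and first Chern class, and its index is twice the symmetric form
\[
b(U,U')=|\Gamma|dd'\epsilon_1\epsilon_2-\big(\eta(U),\eta(U')\big).
\]
Now let $U^a=V^a-V^{a-1}$. Because $\sum_aU^a=0$,
\[
\Delta\coloneqq\sum_a\big(E(V^a,V^{a-1})-E(V^a,V^a)\big)=\sum_a\big(M(V^a-V^0)\ov{U^a}\big)^\Gamma .
\]
Hence $\rk\Delta=c_1(\Delta)=0$, and $\ind(\Delta)=2\sum_ab(V^a-V^0,U^a)=\sum_ab(U^a,U^a)$ by summation by parts.
Finally, $G=u\Delta+(u-1)\sum_aE(V^a,V^a)$, and we apply \eqref{c1}.
\end{proof}

In particular,
\begin{equation}\label{thetavar}
\vartheta(G;T)=u^{-|k|}\theta(G;T).
\end{equation}
The product $\prod_a\Theta_{c_a}(\xi\,\sd(V^a)/\sd(V^{a-1}))$ has index $\sum_a|\eta+\eta(V^a)-\eta(V^{a-1})|^2$.
Adding this to $\ind(G)$ gives
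\begin{equation}\label{Qk}
\mathcal Q_k=2|k|m(m+\epsilon_1+\epsilon_2)+|\Gamma|\epsilon_1\epsilon_2\sum_ad_a^2+N|\eta|^2,
\end{equation}
in which the Chern roots no longer appear.

\section{The plane}\label{Plane}
In this section $r=1$, and we write $\sW=\sW_0$.

\subsection{A second operator}
Let $w_\lambda=u^{-|\lambda|}\Omega[(1-u)E_{\lambda,\lambda}]$.
The $(q,t)$-Nekrasov--Okounkov formula \cite[Theorem~1.3]{RW}, \cite[Theorem~1.0.2]{CRV} states that
\begin{equation}\label{qtNO}
\sum_\lambda T^{|\lambda|}w_\lambda=\sP(T).
\end{equation}
Let $\Lambda=\bigoplus_k\Lambda_k$ be the ring of symmetric functions over $\QQ(q,t,u)(\!(T)\!)$, and let $\TT[AX]$ be the translation $f[X]\mapsto f[X+A]$. Define
\[
\sO=\frac1{\sP(T)}\sum_\lambda T^{|\lambda|}w_\lambda\,\Omega\bigg[\frac{(u^{-1}-1)\ov I_\lambda X}M\bigg]\,\TT\big[(1-uqt)I_\lambda X\big].
\]
The relation $\TT[AX]\Omega[BX]=\Omega[AB]\Omega[BX]\TT[AX]$ and the cyclicity of the trace give the standard formula
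\[
\Tr\prod_{a=1}^N\Big(\Omega[B_aX]\,\TT[A_aX]\,Q_a^D\Big)=\frac1{(p;p)_\infty}\,\Omega\Bigg[\sum_{a\prec b}\frac{x_a}{x_b}A_aB_b\Bigg].
\]
Combining it with \eqref{EI} and Lemma~\ref{Expand}, we find
\begin{equation}\label{TraceO}
\sP(T)^N\Tr\big(\sO Q_1^D\cdots\sO Q_N^D\big)
=\frac1{(p;p)_\infty}\sum_{\vec\lambda}\prod_aT^{|\lambda^a|}w_{\lambda^a}\cdot\Omega\Bigg[-\frac\kappa M\sum_{a\prec b}\frac{x_a}{x_b}I_{\lambda^a}\ov I_{\lambda^b}\Bigg]
=\sP_c\mathcal Z_c .
\end{equation}
It therefore suffices to show that $\sO$ and $\sW$ are conjugate by a graded automorphism of $\Lambda$.
We first compare the two traces at $Q_N=0$, where they become the vacuum expectation values
\[
\sA(q,t;x)=\big\langle\sO Q_1^D\sO\cdots Q_{N-1}^D\sO\big\rangle,\qquad
\sB(q,t;x)=\big\langle\sW Q_1^D\sW\cdots Q_{N-1}^D\sW\big\rangle .
\]
Both series are symmetric in $q$ and $t$, by transposing partitions, and both equal $1$ when all $Q_a$ vanish.
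When dealing with them we put $k_0=k_N=0$, so that $Q^k=\prod_ax_a^{d_a}$.

\subsection{Poles}
We use Okounkov's factorization lemma \cite[Lemma~5.3.4]{Ok}; see \cite{Ren} for a detailed proof and \cite[Theorem~3.21]{Thi} for multigraded systems.
It concerns $\bT$-equivariant $\ZZ/2$-graded sheaves $\mathcal F_n$ on $\Sym^n\CC^2$, coherent in each degree of an auxiliary grading.
These should carry associative and commutative isomorphisms $\mathcal F_{n+n'}\cong\mathcal F_n\boxtimes\mathcal F_{n'}$ over pairs of disjoint cycles.
The conclusion is that each coefficient of $\Log\sum_nz^n\chi(\mathcal F_n)$ is the Euler characteristic of a class in $K_\bT(\CC^2)$, and so is a Laurent polynomial divided by $M$.

\begin{lem}\label{Poles}
The coefficients of $\Log\sA$ and $\Log\sB$ lie in $M^{-1}\QQ[q^{\pm1},t^{\pm1},u^{\pm1}]$.
\end{lem}

\begin{proof}
Consider a series in formal variables $z_a$ and $y_i$ of the form
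\begin{equation}\label{Generic}
\sum_{\vec\lambda}\prod_az_a^{|\lambda^a|}\Omega[E_{\lambda^a,\lambda^a}]\cdot\Omega\Big[\sum_iy_iG_i\Big],
\end{equation}
where each $G_i$ is $\pm E_{\lambda^a,\lambda^b}$ for some $a,b$.
Let $Z_a$ be the universal subschemes over $\prod_a\Hilb_{n_a}(\CC^2)$.
Then $E_{\lambda^a,\lambda^b}$ is the character at $\vec\lambda$ of the perfect complex
\[
qt\,R\Gamma(\OO_{Z_a})\oplus R\Gamma(\OO_{Z_b})^\vee\oplus qt\,R\!\Hom(\OO_{Z_b},\OO_{Z_a})[1].
\]
This complex is canonically additive when the $Z_a$ split into two groups with disjoint supports.
By localization, \eqref{Generic} is the generating function for the Euler characteristics of the symmetric algebra on a sum of shifts of such complexes.
Push this algebra forward to $\Sym^{n_1+\dots+n_N}\CC^2$ and take cohomology sheaves.
By the K\"unneth formula they form a factorizable system, so the lemma quoted above applies to \eqref{Generic}.

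By \eqref{EI}, the series $\sB$ is obtained from \eqref{Generic} by substituting monomials for the $z_a$ and $y_i$.
So is $\sA$, up to the factor $\sP(T)^{-N}\Omega[-\frac\kappa M\sum_{a<b\le N}x_a/x_b]$.
Each $y_i$ is sent either to a monomial of positive degree in $T$ and the $Q_a$, or to $u$.
In the latter case $G_i=-E_{\lambda^a,\lambda^b}$, so each summand is a polynomial in $y_i$.
The substitution is thus well defined, and it commutes with $\Log$.
\end{proof}

\subsection{Blow-up equations}
For a series $F(q,t;x)$ and $\ell\in\ZZ^N$, put
\[
\widehat F_\ell=F(q,t/q;x_1q^{\ell_1},\dots,x_Nq^{\ell_N})\,F(q/t,t;x_1t^{\ell_1},\dots,x_Nt^{\ell_N}).
\]
We say that $F$ satisfies the \emph{blow-up equation} if, identically in $z$,
\begin{equation}\label{BU}
\sum_{\ell\in\ZZ^N}\prod_{a=1}^N\Big(T^{\binom{\ell_a}2}(zu^{-a})^{\ell_a}\Big)\big(\widehat F_\ell-F\big)=0 .
\end{equation}
For a function $f(q,t)$ we abbreviate $f^+=f(q,t/q)$ and $f^-=f(q/t,t)$.

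\subsubsection{The series $\sA$}

\begin{prop}\label{BlowA}
The series $\sA$ satisfies \eqref{BU}.
\end{prop}

\begin{proof}
For the moduli spaces of framed rank $N$ sheaves on $\CC^2$, form the sum of the $\chi_{-u}$-genera, each multiplied by $u^{-\dim/2}T^{\dim/2N}$.
Do the same on the blow-up of the origin, with first Chern class $-j$ times the exceptional curve.
The main theorem of \cite{KLT} says that the second series is the first multiplied by
\begin{equation}\label{KLT}
\frac1{(T;T)^N_\infty}\sum_{\ell_1+\dots+\ell_N=j}T^{(\sum_a\ell_a^2-j^2/N)/2}\,u^{\sum_{a<b}(\ell_a-\ell_b)/2}.
\end{equation}
A fixed point on the blow-up consists of a vector $\ell$ and two $N$-tuples of partitions.
Its cotangent character is the sum of the two characters occurring in $\widehat\sA_\ell$ and of $\sum_{a\neq b}(x_a/x_b)e_{\ell_a-\ell_b}$, where
\[
e_n=\frac{qt}M-q^n\bigg(\frac{qt}M\bigg)^+-t^n\bigg(\frac{qt}M\bigg)^-
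\]
is a sum of $\binom n2$ monomials \cite[Section~3]{NY}.
For $a<b$ and $n=\ell_a-\ell_b$, the characters $e_n$ and $e_{-n}$ together contribute
\[
u^{n/2}\,\Omega\bigg[\frac{x_a}{x_b}\big((1-u)e_n+(1-u^{-1})\ov e_{-n}\big)\bigg]
=u^{n/2}\,\Omega\bigg[\frac{x_a}{x_b}\Big(\frac\kappa M-q^n\Big(\frac\kappa M\Big)^+-t^n\Big(\frac\kappa M\Big)^-\Big)\bigg].
\]
The plethystic exponentials here multiply to $\widehat{(\sP_c)}_\ell/\sP_c$ at $p=0$.
Moreover $\sP(T)^+\sP(T)^-=\sP(T)/(T;T)_\infty$, since $e_0=0$.
By \eqref{TraceO}, the theorem of \cite{KLT} is therefore the coefficient of $z^j$ in \eqref{BU}, up to a monomial depending only on $j$.
\end{proof}

\subsubsection{The series $\sB$}

\begin{prop}\label{BlowB}
The series $\sB$ satisfies \eqref{BU}.
\end{prop}

\begin{proof}
Write $\sB=\sum_kb_kQ^k$.
Replace $z$ by $-z$ in \eqref{BU} and apply the Jacobi triple product.
Up to the factor $(T;T)_\infty^N$, the coefficient of $Q^k$ becomes
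\[
R_k=\sum_{k'+k''=k}b_{k'}^+\,b_{k''}^-\prod_{a=1}^N\theta\big(zu^{-a}q^{d'_a}t^{d''_a};T\big)-b_k\prod_{a=1}^N\theta(zu^{-a};T).
\]
Suppose that $R_k\neq0$, with $|k|$ minimal. Then $k\ne0$.

We first find the transformation law of $R_k$.
By \eqref{thetavar} and $\sum_ad'_a=\sum_ad''_a=0$, we may replace $\theta$ by $\vartheta$ throughout at the cost of one common monomial in $z^{1/2}$ and $u^{1/2}$.
Each term is then $\vartheta(G;T)$ for a character $G$ of rank $N$.
Let $z=e^{2\pi\ii s}$.
By Lemma~\ref{Index}, the terms belonging to $(k',k'')$ have index
\begin{multline*}
2|k'|m(m+\epsilon_2)+\epsilon_1(\epsilon_2-\epsilon_1)\sum_a(d'_a)^2+2|k''|m(m+\epsilon_1)+(\epsilon_1-\epsilon_2)\epsilon_2\sum_a(d''_a)^2\\
+\sum_a(s-am+d'_a\epsilon_1+d''_a\epsilon_2)^2 .
\end{multline*}
Since $\sum_aad'_a=-|k'|$ and $\sum_aad''_a=-|k''|$, this equals
\begin{equation}\label{RIndex}
2|k|m(m+\epsilon_1+\epsilon_2)+\epsilon_1\epsilon_2\sum_ad_a^2+\sum_a(s-am)^2,
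\end{equation}
which is also the index of the remaining terms.
Hence lattice translations and $SL_2(\ZZ)$ multiply $R_k$ by nonvanishing holomorphic functions.

Next we show that the coefficients of $R_k$ in $T$ are Laurent polynomials.
Let $f=g/M$, where $g$ is a Laurent polynomial symmetric in $q$ and $t$.
Then $q^nf^++t^nf^--f$ is a Laurent polynomial for every $n$, because its simple poles along $q=1$, $t=1$ and $q=t$ cancel.
By Lemma~\ref{Poles}, the coefficients of $\widehat\sB_\ell/\sB$ are therefore Laurent polynomials.
By minimality, $R_k$ is also the coefficient of $Q^k$ in $\sB^{-1}\sum_{k'}R_{k'}Q^{k'}$, and the claim follows.

Any polar hypersurface of $R_k$ has the form $i\epsilon_1+j\epsilon_2=n+n'\tau$ with integer coefficients, and by applying $SL_2(\ZZ)$ we may assume $n'=0$.
Let $\Pi$ be the product of $1-w$ over all factors $\theta(w;T)$ in the denominators of $R_k$.
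On a bounded region in $(\epsilon_1,\epsilon_2,m,s)$, the function $\Pi R_k$ is holomorphic for $|T|$ small.
All of its Taylor coefficients in $T$ are divisible by $\Pi$, so $R_k$ is itself holomorphic there.
Thus $R_k$ has no poles.

By \eqref{RIndex}, $R_k$ is a holomorphic function of $q\in\CC^*$ which is multiplied by $u^{-|k|}t^{-\sum_ad_a^2/2}$ under $q\mapsto Tq$.
For generic $u$ this constant is not a power of $T$, so all Laurent coefficients of $R_k$ in $q$ vanish.
This is a contradiction.
\end{proof}

\subsubsection{Uniqueness}

\begin{prop}\label{Open}
For every $N$ we have $\sA=\sB$.
\end{prop}

\begin{proof}
Suppose not, and let $f\,T^nQ^k$ be a nonzero term of $\sA-\sB$ of least total degree.
Then $k\neq0$, and $f$ is also a coefficient of $\Log\sA-\Log\sB$.
So $Mf$ is a Laurent polynomial, symmetric in $q$ and $t$.
In the difference of the two blow-up equations, only $\ell\in\{0,1\}^N$ contributes to $T^nQ^k$, and we get
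\[
\Phi(q)f^++\Phi(t)f^-=\Phi(1)f,\qquad\text{where}\quad\Phi(y)=\prod_{a=1}^N(1+zu^{-a}y^{d_a}).
\]
Let $J=\{a\mid d_a\ne0\}$, which has at least two elements.
For $a\in J$, setting $z=-u^aq^{-d_a}$ yields
\begin{equation}\label{Ratio}
\frac{f^-}f=\prod_{b\in J}\frac{1-u^{a-b}q^{-d_a}}{1-u^{a-b}q^{-d_a}t^{d_b}} .
\end{equation}
The right-hand side must be the same for all $a\in J$.
Its poles in $t$ are the solutions of $t^{d_b}=u^{b-a}q^{d_a}$.
Those not involving $u$ are the solutions of $(t/q)^{d_a}=1$, so $e=|d_a|$ is independent of $a$.
Comparing the exponents of $u$ in the other poles shows that $\max_{b\in J}|b-a|$ is independent of $a$ too.
Therefore $J=\{a,a+h\}$ for some $h\ge1$, and $d_a=-d_{a+h}=e$.

The function
\[
f_0=\frac{1-u^h(qt)^e}{(1-q^e)(1-t^e)}
\]
also satisfies \eqref{Ratio}.
Thus the rational function $f/f_0$ is invariant under $q\mapsto q/t$, and so it is independent of $q$.
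By symmetry it is a function $g(u)$ of $u$ alone.
As $Mf$ is a Laurent polynomial, we conclude that
\[
e=1,\qquad Q^k=Q_a\cdots Q_{a+h-1},\qquad Mf=g(u)(1-u^hqt).
\]

The coefficient of this monomial $Q^k$ in $\sB$ is
\begin{equation}\label{Boxes}
\frac{\vartheta(u+uqt;T)\,\vartheta(uq+ut;T)^{h-1}}{\vartheta(q+t;T)^h},
\end{equation}
which is invariant under $u\mapsto1/uqt$.
The same is true of $\kappa$ and $w_\lambda$, and hence of $\sA$ and of $f$.
This involution sends $u^j(qt)^i$ to $u^{-j}(qt)^{i-j}$, and only $i=0,1$ occur in $Mf$.
So $Mf=g_0+g_1qt+g_2(u^{-1}+uqt)$ with $g_i\in\QQ$.
Comparison with $g(u)(1-u^hqt)$ gives $g_1+g_2u=-u^h(g_0+g_2u^{-1})$.
This forces $h=1$ and $f=g_0\kappa/M$.

It remains to see that $g_0=0$.
We divide the coefficients of $Q_a$ in $\sA$ and in $\sB$ by $-\kappa/M$ and set $u=1$, so that $w_\lambda=1$.
By \eqref{TraceO} and \eqref{Boxes}, the results are
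\[
(T;T)_\infty^2\sum_\lambda T^{|\lambda|}I_\lambda\sum_\lambda T^{|\lambda|}\ov I_\lambda
\qquad\text{and}\qquad
\frac{(T,T,qtT,T/qt;T)_\infty}{(qT,tT,T/q,T/t;T)_\infty}.
\]
Now $I_\lambda$ is the sum of $\chi_\square$ over the addable boxes of $\lambda$, minus $qt$ times the sum over its removable boxes.
Counting the partitions for which $(i,j)$ is addable, and using the $q$-binomial theorem twice, we obtain
\[
\sum_\lambda T^{|\lambda|}I_\lambda=(1-qtT)\sum_{i,j\ge0}\frac{q^it^jT^{ij+i+j}}{(T;T)_i(T;T)_j}=\frac{(qtT;T)_\infty}{(qT,tT;T)_\infty}.
\]
The two expressions thus agree, and $f=0$, a contradiction.
\end{proof}

\subsection{Graded trace}
Vacuum expectation values of all lengths determine traces.
The argument is the uniqueness of minimal realizations, familiar from the theory of weighted automata \cite{Sch}.

\begin{prop}\label{Closed}
Theorem~\ref{MainCyclic} holds for $r=1$.
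\end{prop}

\begin{proof}
Let $Y$ be $\sO$ or $\sW$, with blocks $Y_{k,l}\colon\Lambda_l\to\Lambda_k$.
For a word $\mathbf k=(k_1,\dots,k_s)$ with $s\ge0$, put
\[
Y(k;\mathbf k)=Y_{k,k_1}Y_{k_1,k_2}\cdots Y_{k_s,0}\in\Lambda_k,\qquad
Y(\mathbf k;k)=Y_{0,k_1}Y_{k_1,k_2}\cdots Y_{k_s,k}\in\Lambda_k^* .
\]
We claim that for $Y=\sO$ these span $\Lambda_k$ and $\Lambda_k^*$.
It is enough to check this at $T=0$.
There $\sO Q_1^D\cdots Q_s^D\sO\cdot1$ is an invertible scalar series times
\[
\Omega\big[(1+Q_1+Q_1Q_2+\dots+Q_1\cdots Q_s)(u^{-1}-1)X/M\big].
\]
For $s\ge k$, its coefficients include $h_\nu[(u^{-1}-1)X/M]$ for all partitions $\nu$ of $k$, and these form a basis of $\Lambda_k$.
The covectors are treated in the same way, with $1-uqt$ in place of $(u^{-1}-1)/M$.

By Proposition~\ref{Open}, the matrix of pairings $Y(\mathbf k;k)Y(k;\mathbf k')$ is the same for $\sO$ and for $\sW$.
By the claim it has rank $\dim\Lambda_k$, so the vectors and covectors of $\sW$ span as well.
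For either operator, the linear relations among the vectors $Y(k;\mathbf k)$ form the kernel of this matrix.
Hence $\sO(k;\mathbf k)\mapsto\sW(k;\mathbf k)$ defines an automorphism $g_k$ of $\Lambda_k$, and $g_k\sO_{k,l}=\sW_{k,l}g_l$.
We may therefore replace $\sO$ by $\sW$ in \eqref{TraceO}.
\end{proof}

\section{Wall-crossing}\label{WallSec}
We return to an arbitrary $\Gamma$ and suppress the nome.
Fix $\Gamma$-modules $V^a$ and $W^a$ for $a\in\ZZ/n\ZZ$, and let $X_\zeta=\prod_a\MM_\zeta(v^a,W^a)$.
Let $\Xi$ be an entire function of the Chern roots of the $V^a_j$, and possibly of further parameters.
We assume that $\Xi$ is symmetric in the roots of each bundle and that it has an index.

\begin{thm}\label{Wall}
Suppose that the sum of the indices of $\Xi$ and of $\sum_a\big(uE(V^a,V^{a-1})-E(V^a,V^a)\big)$ does not involve the Chern roots of the $V^a_j$. Then
\begin{equation}\label{WallInt}
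\Ell_{X_\zeta}\Big(\Xi\prod_a\vartheta\big(uE(V^a,V^{a-1})\big)\Big)
\end{equation}
is the same for all generic $\zeta$.
\end{thm}

As a function of the Chern roots, $\vartheta(uE(V^a,V^{a-1}))$ has poles.
Our first task is to turn them into tangent directions of a larger moduli space.

\subsection{An extended quiver}

\subsubsection{Isotropic sections}
For points of $\Rep(V,W)$ and $\Rep(V',W')$, consider the maps $C^0\to C^1\to C^2$ given by
\begin{gather*}
\Hom_\Gamma(V,V')\xrightarrow{\;\partial_0\;}\Hom_\Gamma(L\otimes V,V')\oplus\Hom_\Gamma(W,V')\oplus\Hom_\Gamma(qtV,W')\xrightarrow{\;\partial_1\;}\Hom_\Gamma(qtV,V'),\\
\partial_0\phi=(\phi B-B'\phi,\;\phi i,\;-j'\phi),\qquad
\partial_1(b,i_0,j_0)=b_1B_2-B_2'b_1+B_1'b_2-b_2B_1+i_0j+i'j_0 .
\end{gather*}
They satisfy $\partial_1\partial_0\phi=\phi\mu-\mu'\phi$.
Write $C_a^\bullet$ for these spaces when $(V,V')=(V^{a-1},V^a)$. Then
\begin{equation}\label{EC}
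E(V^a,V^{a-1})=qt\,(C_a^1-C_a^0-C_a^2).
\end{equation}
Define
\[
R=\bigoplus_a\Big(\Rep(V^a,W^a)\oplus uqt\,C_a^0\oplus(uqt\,C_a^2)^*\Big),\qquad
\sF=\bigoplus_a\Big(\Hom_\Gamma(qtV^a,V^a)\oplus uqt\,C_a^1\Big).
\]
These are representations of $\sG=\prod_{a,j}GL(V_j^a)$.
They are also representations of the torus $\widetilde\bT$, the product of $\bT$, the framing torus and a factor $\CC^*$ with character $u$.
The new summands of $R$ consist of maps $\phi_a\colon V^{a-1}\to V^a$ and $\psi_a\colon V^a\to V^{a-1}$, so $R$ is again the representation space of a framed quiver.
We have equivariant maps
\[
\sigma_1=(\mu_a,\;\partial_0\phi_a)_a\colon R\to\sF,\qquad
\sigma_2=(\phi_a\psi_a-\psi_{a+1}\phi_{a+1},\;\partial_1^*\psi_a)_a\colon R\to\sF^*,
\]
and the formula for $\partial_1\partial_0$ gives $\langle\sigma_1,\sigma_2\rangle=0$.
Let $Z\subset R$ be their common zero locus.
On $Z$ the moment maps vanish, the operators $\phi=\bigoplus\phi_a$ and $\psi=\bigoplus\psi_a$ commute with each other and with $B$, and $\phi i=\psi i=0=j\phi=j\psi$.

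We define $\zeta$-stability on $R$ as before, using the same $\zeta$ for every $a$, and testing only subspaces $\bigoplus_aU^a$ that are also preserved by $\phi$ and $\psi$.
The stable quotient $Y_\zeta$ is smooth.

\begin{lem}\label{Zero}
\leavevmode
\begin{enumerate}[(i)]
\item The only $\widetilde\bT$-fixed point of the affine quotient $Z\git\sG$ is the origin.
\item The image of $Z$ in $Y_\zeta$ is $X_\zeta$, embedded by $\phi=\psi=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Represent a fixed point by a semisimple representation, treating the framing as one extra vertex.
The spectra of $\phi$ and $\psi$ are invariant under scaling, so both operators are nilpotent.
The kernel of $\phi$, together with the framing vertex, is a subrepresentation which meets every simple summand.
Hence $\phi=0$, and likewise $\psi=0$.
All traces of oriented cycles in $B,i,j$ have nonzero weight for the scalars in $\bT$, so they vanish too.

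(ii) Take a stable point of $Z$.
For each $a$, choose a submodule $U^a\subset\ker j_a$ that maximizes $\zeta\cdot\dim U^a$.
Then $\zeta$ is positive on each nonzero quotient of $U^a$.
The space $U^a+\phi_aU^{a-1}$ is a submodule of $\ker j_a$, and its quotient by $U^a$ is a quotient of $U^{a-1}$.
By maximality, $\phi_aU^{a-1}\subset U^a$.
The same holds for $\psi$, so stability forces $\bigoplus_aU^a=0$.
Together with the dual argument, this shows that each $(B_a,i_a,j_a)$ is stable.
Now the image of $\phi_a$ is a submodule of $\ker j_a$, and it is also the quotient of $V^{a-1}$ by a submodule containing $\im i_{a-1}$.
If it were nonzero, $\zeta$ would be both negative and positive on it.
So $\phi=0$, and similarly $\psi=0$.
Conversely, a tuple of stable points is stable.
\end{proof}

\subsubsection{The localized Euler class}
Let $Y$ be a smooth quotient by $\sG$ that is projective over $R\git\sG$ and to which $\sF$, $\sigma_1$ and $\sigma_2$ descend.
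Choose a Hermitian metric on $\sF$ invariant under the compact part of the torus.
It turns $\sigma_2$ into a smooth section of $\sF$ orthogonal to $\sigma_1$.
The sum $\sigma$ of these two sections vanishes exactly on the image of $Z$, and so defines an equivariant Euler class $e(\sF,\sigma)$ supported there (compare \cite{OT}).
This class does not depend on the metric.
We interpret $\vartheta(\sF)$ as $e(\sF,\sigma)$ times the entire class $\vartheta(\sF)/e(\sF)$.
By Lemma~\ref{Zero}(i), its support meets the $\widetilde\bT$-fixed locus in a compact set.
Integrals over $Y$ containing $\vartheta(\sF)$ are therefore defined by localization.

\begin{lem}\label{Extend}
The integral \eqref{WallInt} equals $\Ell_{Y_\zeta}(\Xi\,\vartheta(\sF))$, up to a sign independent of $\zeta$.
\end{lem}

\begin{proof}
The locus $Y'\subset Y_\zeta$ where $\phi=\psi=0$ has normal bundle $\bigoplus_a\big(uqt\,C_a^0\oplus(uqt\,C_a^2)^*\big)$.
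It is thus open and closed in the fixed locus of the last factor of $\widetilde\bT$.
By Lemma~\ref{Zero}(ii), only $Y'$ contributes.
On $Y'$ we have $\sigma=(\mu_a,0)_a$, and the moment maps cut out $X_\zeta$ transversally.
The claim follows from \eqref{EC}, as $\vartheta$ is odd.
\end{proof}

\subsection{Simple walls}
Following Mochizuki \cite{Moc}, we add flags in order to break each wall into simple ones.

\begin{proof}[Proof of Theorem~\ref{Wall}]
Let $\Fl$ be the flag variety of $\sG$, and let $K$ be the set indexing the Chern roots $y_l$ of all the $V_j^a$.
A strictly dominant weight $\omega\in\QQ^K$ defines a GIT quotient $\widetilde Y_\omega$ of $R\times\Fl$.
If $\omega$ is close to the central weight given by $\zeta$, then $\widetilde Y_\omega$ is a $\Fl$-bundle over $Y_\zeta$.
In that case
\[
\mathcal J(\omega)=\Ell_{\widetilde Y_\omega}\big(\Xi\,\vartheta(\sF)\,\vartheta(T^*\Fl)\big)
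\]
is $\Ell_{Y_\zeta}(\Xi\,\vartheta(\sF))$ times the Euler characteristic of $\Fl$.
By Lemma~\ref{Extend}, it suffices to show that $\mathcal J(\omega)$ is the same for all general $\omega$.

The stabilizer of a polystable point is connected and reductive, and it fixes a flag, so it is a torus.
It acts by scaling the unframed summands of the flagged representation independently.
These summands occupy disjoint nonempty sets $J\subset K$ of positions in the flags, and semistability requires $\sum_{l\in J}\omega_l=0$ for each of them.
A general path meets these hyperplanes one at a time.
So let $\omega_\pm$ lie on the two sides of a single hyperplane, belonging to a set $J$.
On the wall, every strictly polystable point has stabilizer $\CC^*$, acting on the Chern roots by $y_l\mapsto y_l+s$ for $l\in J$.

Thaddeus's master space \cite{Tha} for this wall is a smooth orbifold, projective over $R\git\sG$.
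It has a $\CC^*$-action, trivial on $R\git\sG$, whose fixed locus consists of the divisors $\widetilde Y_{\omega_\pm}$ and the locus $Y_0$ of strictly polystable points.
Let $\mathcal N$ be the normal bundle of $Y_0$.
It is the part of $R+T\Fl-\operatorname{Lie}\sG$ on which the stabilizer acts nontrivially, and its weights are $\pm1$.

Let $\Psi$ be a polynomial in the Chern roots and equivariant parameters.
The integral of $e(\sF,\sigma)\Psi$ over the master space has no poles in $s$.
Indeed, by Lemma~\ref{Zero}(i) it can be computed by pushing forward to $Z\git\sG$ and localizing there with respect to $\widetilde\bT$ alone.
Summing the residues in $s$ of the contributions of the three fixed loci, we get
\begin{equation}\label{Res}
\int_{\widetilde Y_{\omega_+}}e(\sF,\sigma)\Psi-\int_{\widetilde Y_{\omega_-}}e(\sF,\sigma)\Psi
=\mathrm{const}\cdot\int_{Y_0}e(\sF^{\mathrm{fix}},\sigma)\oint\frac{e(\sF^{\mathrm{mov}})\,\Psi}{e(\mathcal N)}\,ds .
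\end{equation}
Here $\sF=\sF^{\mathrm{fix}}\oplus\sF^{\mathrm{mov}}$ is the decomposition under the stabilizer, and the contour encloses all zeros of $e(\mathcal N)$.
When the equivariant parameters are small we can take a fixed small circle as the contour.
By Taylor expansion, \eqref{Res} then holds for any $\Psi$ that is holomorphic near the origin.

We apply this to the integrand of $\mathcal J$.
Up to a factor independent of $s$, the function under the contour integral is
\[
\Xi\,\frac{\vartheta(\sF^{\mathrm{mov}})\,\vartheta\big((T^*\Fl)^{\mathrm{mov}}\big)}{\vartheta(\mathcal N^*)}
=\pm\,\Xi\;\vartheta\bigg(\sum_a\big(uE(V^a,V^{a-1})-E(V^a,V^a)\big)^{\mathrm{mov}}\bigg).
\]
By the hypothesis on the index, the right-hand side is an elliptic function of $s$.
The left-hand side shows that its poles are the lattice translates of the zeros of $e(\mathcal N)$, since the weights on $\mathcal N$ are $\pm1$.
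The contour therefore encloses each pole exactly once modulo the lattice, and the residues add up to zero.
Hence $\mathcal J(\omega_+)=\mathcal J(\omega_-)$ for small parameters, and by analytic continuation for all.
\end{proof}

\begin{cor}\label{Indep}
Neither $\Ell(\MM_\zeta(v,W);p)$ nor $\mathcal S_{c,k}$ depends on the generic stability parameter.
\end{cor}

\begin{proof}
For the first, take $n=1$ and $\Xi=1$, and use \eqref{c1}.
For the second, take $n=N$, let $\Xi$ be the product of the $\Theta_{c_a}$, and use \eqref{Qk}.
\end{proof}

\section{Nekrasov--Okounkov formulas}\label{Proof}

\subsection{The minimal resolution}
Let $S$ be the minimal resolution of $\CC^2/\Gamma$.
Its Euler characteristic is $r$, and its symplectic form has weight $qt$.

\subsubsection{Quiver varieties as Hilbert schemes}
We quote the McKay correspondence \cite{KV} and the monad description of sheaves on $S$ \cite{KN,Nak07}; see also \cite{Kuz}.

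\begin{prop}\label{McKay}
There is a $\Gamma\times\bT$-equivariant vector bundle $\mathcal P$ on $S$, whose fibers are regular representations and with $\mathcal P^\Gamma=\OO_S$, such that $G\mapsto G^S=(G\otimes\mathcal P)^\Gamma$ has the following properties.
\begin{enumerate}[(i)]
\item For virtual $\Gamma\times\bT$-modules $G$ and $H$, we have $\chi\big(S,G^S\,\ov{H^S}\big)=(G\ov H/M)^\Gamma$.
\item Given finitely many dimension vectors $v$, there is a generic $\zeta$ such that the following holds for each of them and for each one-dimensional $\rho_c$.
The variety $\MM_\zeta(v,\rho_c)$ is equivariantly isomorphic to $\Hilb_n(S)$, where $n=v_c-\frac12v\cdot Cv$.
On $\Hilb_n(S)\times S$, the class $(\rho_c-MV)^S$ is that of the universal ideal sheaf $\II$ tensored with a line bundle.
\end{enumerate}
\end{prop}

The parameter $\zeta$ in (ii) is taken close to a fixed general point of the hyperplane $\zeta\cdot\delta=0$.
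Put $\gamma=\varpi_c-\sum_jv_j\beta_j$.
By the description of the weights of a level one module \cite[Section~12.6]{Kac}, the map $v\mapsto(\gamma,n)$ is a bijection from the dimension vectors with $n\ge0$ onto $(\varpi_c+\sR)\times\ZZ_{\ge0}$.
Expanding $|\gamma|^2$ gives
\begin{equation}\label{v0}
v_0=n+\tfrac12\big(|\gamma|^2-|\varpi_c|^2\big).
\end{equation}
For a line bundle $\LL$ on $S$, let $\LL_{(n)}$ be the line bundle on $\Hilb_n(S)$ obtained by descending $\LL^{\boxtimes n}$ to $\Sym^nS$ and pulling back.
On a product of two Hilbert schemes, put
\[
E_S(\II,\II';\LL)=qt\,\chi\big(S,(1-\II\,\ov{\II'})\LL\big).
\]
Finally, let $\LL_\gamma=\bigotimes_{j\ge1}(\det\rho_j^S)^{\gamma_j}$.

\begin{lem}\label{Dictionary}
Under the isomorphisms of Proposition~\ref{McKay}(ii), the following hold.
\begin{enumerate}[(i)]
\item On $\MM_\zeta(v,\rho_c)\times\MM_\zeta(v',\rho_{c'})$,
\[
E(V,V')=E_S(\II,\II';\LL_{\gamma-\gamma'})+qt\Big((\rho_c\ov\rho_{c'}/M)^\Gamma-\chi(S,\LL_{\gamma-\gamma'})\Big).
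\]
The second summand is a finite character, which vanishes if $(c,\gamma)=(c',\gamma')$.
\item On $\MM_\zeta(\alpha+k\delta,\rho_0)$, the line bundle $\sd_j(V)$ is $(\det\rho_j^S)_{(k)}$ times a character of $\bT$ independent of $k$.
\end{enumerate}
\end{lem}

\begin{proof}
The line bundle in Proposition~\ref{McKay}(ii) is the determinant of $\rho_c^S-\sum_iV_i\otimes(M\rho_i)^S$.
By \eqref{Mdelta}, the class $(M\rho_i)^S$ has rank zero and determinant $\bigotimes_j(\det\rho_j^S)^{C_{ij}}$.
Hence
\begin{equation}\label{IL}
(\rho_c-MV)^S=\II\otimes\LL_\gamma .
\end{equation}
The formula in (i) now follows from \eqref{EV} and Proposition~\ref{McKay}(i).
The second summand is the value of $E(V,V')$ for $n=n'=0$, so it is finite.
It vanishes in the stated case because $\chi(S,\OO_S)=(1/M)^\Gamma$.

For (ii), note that $\gamma$ is the same for $\alpha+k\delta$ as for $\alpha$.
Let $V^\circ$ be the tautological module on the point $\MM_\zeta(\alpha,\rho_0)$.
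By \eqref{IL} we have $(M(V-V^\circ))^S=(1-\II)\LL_\gamma$, and so
\[
V_j-V_j^\circ=\chi\big(S,(1-\II)\LL_\gamma\,\ov{\rho_j^S}\big).
\]
The right-hand side is the tautological bundle $\mathcal G^{[k]}$ of $\mathcal G=\LL_\gamma\otimes(\rho_j^S)^\vee$, which has rank $\delta_j$ on $S$.
The claim follows from $\det\mathcal G^{[k]}=(\det\mathcal G)_{(k)}\otimes(\det\OO^{[k]})^{\rk\mathcal G}$.
\end{proof}

\subsubsection{The formula on $S$}
Let $\LL_a$, for $a\in\ZZ/N\ZZ$, be equivariant line bundles on $S$.
On $H_n=\prod_a\Hilb_{n_a}(S)$ put
\[
\sT_S=\sum_{a,b=1}^N\frac{x_a}{x_b}E_S(\II_a,\II_b;\LL_a/\LL_b),
\]
and let $\sT_S'=\sT_S-T^*H_n$ be the sum of the terms with $a\neq b$.

\begin{prop}\label{Surface}
We have
\begin{multline*}
\frac1{(p;p)_\infty^r}\,\Omega\Bigg[-\kappa\sum_{a\prec b}\frac{x_a}{x_b}\chi(S,\LL_a/\LL_b)\Bigg]\sum_{n\in\ZZ_{\ge0}^N}T^{|n|}\Ell_{H_n}\bigg(\frac{\vartheta(u\sT_S;p)}{\vartheta(\sT'_S;p)};p\bigg)\\
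=\sP(T)^N\sum_{k\in\ZZ_{\ge0}^N}Q^k\Ell_{H_k}\Bigg(\prod_{a=1}^N\vartheta\big(uE_S(\II_a,\II_{a-1};\OO_S);T\big)\,(\LL_a/\LL_{a+1})_{(k_a)};T\Bigg).
\end{multline*}
\end{prop}

\begin{proof}
Suppose first that $\Gamma$ is cyclic.
Then $S$ is toric, with $r$ fixed points $P$ whose cotangent weights satisfy $q_Pt_P=qt$.
A fixed point of a Hilbert scheme of $S$ is a choice of a partition at each $P$.
By localization on $S$, the classes $E_S$, the characters $\chi(S,\LL)$ and $(1/M)^\Gamma=\chi(S,\OO_S)$ are sums over $P$.
The line bundle $\LL_{(k)}$ restricts to $\prod_P(\LL|_P)^{|\mu_P|}$.
So the identity is the product over $P$ of the identities of Proposition~\ref{Closed}, with $(q,t,x_a)$ replaced by $(q_P,t_P,x_a\LL_a|_P)$.

Otherwise, $S^\bT$ consists of isolated points and one $(-2)$-curve.
Every $\bT$-fixed finite subscheme is supported on $S^\bT$, so both sides depend only on the formal neighborhood of $S^\bT$.
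Near an isolated point the action can be linearized and the $\LL_a$ are characters.
The Bia\l{}ynicki-Birula cell of the curve is an open subset isomorphic to $T^*\mathbb P^1$, on which the $\LL_a$ are pulled back from $\mathbb P^1$.
We may therefore replace $S$ by a disjoint union of copies of $\CC^2$ and one copy of $T^*\mathbb P^1$.
This surface has a further symplectic $\CC^*$-action, with $r$ isolated fixed points, which lifts to the $\LL_a$.
The toric argument proves the identity for $\bT\times\CC^*$.
As all $\bT$-fixed loci are compact, the additional parameter can be set to $1$.
\end{proof}

\subsection{The main theorems}

\begin{proof}[Proof of Theorem~\ref{Main}]
By Corollary~\ref{Indep}, each term on either side can be computed with a stability parameter as in Proposition~\ref{McKay}(ii).
The fixed locus of the framing torus in $\MM_\zeta(v,W)$ is the union of the products $\prod_a\MM_\zeta(v^a,\rho_{c_a})$ with $\sum_av^a=v$.
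As $v$ varies, these are the spaces $H_n$, one for each $n$ and each choice of $\gamma^a\in\varpi_{c_a}+\sR$.
Put $\LL_a=\LL_{\gamma^a}$.
By Lemma~\ref{Dictionary}(i), the cotangent bundle of $\MM_\zeta(v,W)$ restricts to $\sT_S+\sT^\circ$ for a constant character $\sT^\circ$, and Lemma~\ref{Expand} gives
\[
\sP_c\,\frac{\vartheta(u\sT^\circ;p)}{\vartheta(\sT^\circ;p)}=\frac1{(p;p)^r_\infty}\,\Omega\Bigg[-\kappa\sum_{a\prec b}\frac{x_a}{x_b}\chi(S,\LL_a/\LL_b)\Bigg].
\]
By \eqref{v0}, the left-hand side of the theorem is thus obtained by multiplying the left-hand side of Proposition~\ref{Surface} by
\[
\prod_aT^{(|\gamma^a|^2-|\varpi_{c_a}|^2)/2}\,\xi^{\gamma^a}
\]
and summing over all $\gamma^a$.

On the right-hand side of Proposition~\ref{Surface}, identify $H_k$ with $\prod_a\MM_{\zeta'}(\alpha+k_a\delta,\rho_0)$.
Lemma~\ref{Dictionary} gives $E_S(\II_a,\II_{a-1};\OO_S)=E(V^a,V^{a-1})$ and
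\[
\prod_a(\LL_a/\LL_{a+1})_{(k_a)}=\prod_a\sd(V^a)^{\gamma^a-\gamma^{a+1}}=\prod_a\bigg(\frac{\sd(V^a)}{\sd(V^{a-1})}\bigg)^{\gamma^a},
\]
the constant characters cancelling around the cycle.
Summing over the $\gamma^a$ produces the theta functions \eqref{Theta}, and hence $\mathcal S_{c,k}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainCyclic}]
In Theorem~\ref{Main}, take $\Gamma$ cyclic and all coordinates of $\zeta$ and $\zeta'$ negative.
Stability then means that $\im i$ generates $V$.
The torus fixed points of $\bigsqcup_v\MM_\zeta(v,W)$ are the $N$-tuples of partitions, with $V=\sum_ax_a\rho_{c_a}B_{\lambda^a}$ and cotangent character $\sT_{\vec\lambda}$.
So the left-hand side is $\sP_c\mathcal Z_c$.
Identify an $r$-core with its vector of color counts.
The fixed points of $\MM_{\zeta'}(\alpha+k\delta,\rho_0)$ are then the partitions $\mu$ with $\core(\mu)=\alpha$ and $|\quot(\mu)|=k$.
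By localization and \eqref{thetavar},
\[
\sum_kQ^k\mathcal S_{c,k}=\sum_{\mu^1,\dots,\mu^N}\prod_{a=1}^N\bigg(\frac{Q_a}u\bigg)^{|\quot(\mu^a)|}\,
\frac{\theta\big(uE^{(0)}_{\mu^a,\mu^{a-1}};T\big)}{\theta\big(E^{(0)}_{\mu^a,\mu^a};T\big)}\,
\Theta_{c_a}\bigg(\xi\,\frac{\sd(\mu^a)}{\sd(\mu^{a-1})}\bigg),
\]
where all $\mu^a$ have core $\alpha$ and $\mu^0=\mu^N$.
By \eqref{WDef}, this is the required trace.
\end{proof}

\begin{rem}
As a check on conventions, take $r=N=2$, $c=(0,0)$ and $\alpha=\varnothing$.
After division by $-\kappa$, the coefficient of $T\xi_1^2Q_1$ in Theorem~\ref{MainCyclic} is the identity
\[
\frac{2(1+qt)}{(1-q^2)(1-t^2)}-1-\frac1{qt}=\frac{q^2+q^{-2}}{(1-q^2)(1-t/q)}+\frac{t^2+t^{-2}}{(1-t^2)(1-q/t)} .
\]
\end{rem}

\subsection{\texorpdfstring{$S$}{S}-duality}
Let $\Gamma^\vee$ be the set of $c$ with $\dim\rho_c=1$.
The weights $\varpi_c$ with $c\in\Gamma^\vee$ represent the cosets of $\sR$ in the weight lattice.
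For $c\in(\Gamma^\vee)^N$, define series $F_{c,k}$ in $T$ by
\[
\sum_kF_{c,k}\,Q^k=\frac{\sP_c}{\sP(T)^N}\sum_vT^{v_0+\sum_a|\varpi_{c_a}|^2/2}\,\xi^{\wt(v)}\Ell\big(\MM_\zeta(v,W);p\big).
\]

\begin{cor}\label{SDual}
Each $F_{c,k}$ is the expansion of a meromorphic function of $y=(\epsilon_1,\epsilon_2,m,\eta)$ and of $\tau$ in the upper half-plane.
Its index is the form $\mathcal Q_k$ of \eqref{Qk}, and
\[
F_{c,k}\Big(\frac y\tau,-\frac1\tau\Big)=\frac{(-\ii\tau)^{N(r-1)/2}}{|\Gamma^\vee|^{N/2}}\,e^{\pi\ii\mathcal Q_k(y)/\tau}\sum_{c'\in(\Gamma^\vee)^N}e^{-2\pi\ii\sum_a(\varpi_{c_a},\varpi_{c'_a})}\,F_{c',k}(y,\tau).
\]
\end{cor}

\begin{proof}
By Theorem~\ref{Main}, $F_{c,k}=T^{\sum_a|\varpi_{c_a}|^2/2}\mathcal S_{c,k}$.
Put $\widetilde\Theta_c=T^{|\varpi_c|^2/2}\Theta_c$. Poisson summation gives
\[
\widetilde\Theta_c\Big(\frac\eta\tau,-\frac1\tau\Big)=\frac{(-\ii\tau)^{(r-1)/2}}{|\Gamma^\vee|^{1/2}}\,e^{\pi\ii|\eta|^2/\tau}\sum_{c'\in\Gamma^\vee}e^{-2\pi\ii(\varpi_c,\varpi_{c'})}\,\widetilde\Theta_{c'}(\eta,\tau).
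\]
The rest of the integrand of $\mathcal S_{c,k}$ is $e(TX)\vartheta(G;T)$, with $G$ as in Lemma~\ref{Index}.
Since $\rk G=0$, the factor $\vartheta(G;T)$ transforms with weight zero.
The exponential factors multiply to $e^{\pi\ii\mathcal Q_k(y)/\tau}$, which is free of Chern roots and can be taken outside the integral.
Finally, an integral against $e(TX)$ is unchanged when the nilpotent parts of the Chern roots are divided by $\tau$ in the whole localized integrand, once the factor $\tau^{-\dim}$ from the Euler class of each fixed component is removed.
This gives the stated formula.
\end{proof}

The coefficients with $k_N=0$ give the corresponding statement for equivariant $\chi_y$-genera.

\end{document}
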